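\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
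\DeclareMathOperator{\im}{im}

\title[Flattenings and the barrier for rank methods]{Flattenings of forms and tensors and the barrier for rank methods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A flattening, a matrix whose entries are linear in the coefficients of a form or a tensor, gives a lower bound for border rank. We study how large such a bound can be. For forms of even degree $2k$ in $n+1$ variables the answer is exactly $\binom{n+k}{n}$, the size of the middle catalecticant. In odd degree we prove an upper bound, which is attained when one Betti number of the apolar ring vanishes, as it does for general cubics in an odd number of variables. For tensors in $\CC^m\otimes\CC^m\otimes\CC^m$ we show that no flattening certifies more than $2m+4$. The previous barrier was $6m-4$. Koszul flattenings certify $2m-3$, so they are optimal up to an additive constant. We also deduce that flattenings do not cut out cactus varieties.
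\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

\noindent Minors of matrices of linear forms are the classical equations of secant varieties. This paper determines how far such equations reach in two cases: Veronese varieties, and Segre varieties with three factors.

Let $X\subset\PP(\cT)$ be one of these varieties. The {\em border rank} $\br(F)$ of $F\in\cT$ is the least $r$ such that $[F]$ lies in the secant variety $\Sec_r(X)$.

\begin{definition}\label{flatdef}
A {\em flattening} is a nonzero linear map $M$ from $\cT$ to a space of matrices. Let $\rho(M)$ be the largest rank of $M(F)$ for $[F]\in X$. The {\em potency} of flattenings on $X$ is
\[
\beta(X)=\sup_{M}\ \max_{F\in\cT}\ \frac{\rk M(F)}{\rho(M)},
\]
where $M$ runs over flattenings of all sizes.
\end{definition}

Matrix rank is subadditive and semicontinuous, so $\br(F)\ge \rk M(F)/\rho(M)$. This argument is known as a {\em rank method}. The equations that $M$ gives for $\Sec_r(X)$ are its minors of size $r\rho(M)+1$. Some flattening gives a nonzero equation if and only if $r<\beta(X)$.

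There are two reasons to compute $\beta(X)$. In geometry, catalecticants and the vector bundle equations of Landsberg--Ottaviani \cite{LO1} are flattenings, and one would like to know which secant varieties they can describe. In complexity theory, flattenings are the main source of lower bounds for explicit tensors. For $m\times m\times m$ tensors the best known flattenings stop just below $2m$ \cite{La,DM}. Efremenko--Garg--Oliveira--Wigderson \cite{EGOW} proved that none can pass $8m$, and the theory of cactus varieties lowers this to $6m-4$ \cite{Ga,Bu}. It has remained open where the truth lies between $2m$ and $6m$.

Our first main result concerns forms. For $n,d\ge1$ set
\[
\lambda(n,d)=
\begin{cases}
\dbinom{n+k}{n} & \text{if } d=2k,\\[10pt]
\dfrac{2n+2k+2}{n+2k+2}\dbinom{n+k}{n} & \text{if } d=2k+1.
\end{cases}
\]

\begin{theorem}\label{forms}
For the Veronese variety, $\beta(v_d(\PP^n))\le\lambda(n,d)$. Equality holds
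\begin{enumerate}
\item for every $n$ when $d$ is even,
\item for every even $n$ when $d=3$.
\end{enumerate}
\end{theorem}

Kapustka--Kapustka--Ranestad--Schenck--Stillman--Yuan compare the secant varieties of quaternary quartics with the rank loci of the catalecticant in \cite[\S6]{KKRSSY}. In that case the largest proper secant variety is the catalecticant hypersurface. Already for quaternary sextics no flattening can take over this role.

\begin{corollary}\label{cactus}
Let $n=2$ and $k\ge5$, or $n=3$ and $k\ge3$. There are integers $r$ with
\[
\binom{n+k}{n}\le r<\frac1{n+1}\binom{n+2k}{n}.
\]
For each of them $\Sec_r(v_{2k}(\PP^n))$ is a proper subvariety, it coincides with the $r$-th cactus variety, and no flattening gives a nonzero equation for it.
\end{corollary}

Thus flattenings fail before the cactus varieties fill the ambient space. Our second main result concerns tensors. Write $\beta(m_1,m_2,m_3)$ for the potency on the Segre variety of $\CC^{m_1}\otimes\CC^{m_2}\otimes\CC^{m_3}$.

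\begin{theorem}\label{tensors}
For $m\ge2$,
\[
\beta(m,m,m)\le 2m+4 .
\]
For $2\le m_1\le m_2\le m_3$,
\[
\beta(m_1,m_2,m_3)\le m_2+m_3+2+\frac{2m_3}{m_1-1}.
\]
\end{theorem}

By Landsberg \cite{La} and Derksen--Makam \cite{DM}, Koszul flattenings certify border rank at least $2m-3$ for suitable tensors. Hence
\[
2m-4<\beta(m,m,m)\le 2m+4 .
\]
For the multiplication of $n\times n$ matrices, the bound $2n^2-n$ of \cite{LO2} is within $n+4$ of anything a flattening can prove. Kothari--Moitra--Wein \cite{KMW} show that Koszul--Young flattenings reach $(1-\varepsilon)(m_2+m_3)$ when $m_1\to\infty$ and $m_3/m_2$ is bounded, and that flattenings of the special shape they use cannot pass $m_2+m_3$. Theorem \ref{tensors} shows that this threshold holds asymptotically for all flattenings.

The table below compares our bounds with the explicit cactus barriers that follow from \cite{BR,Ga,Bu}.

\begin{center}
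\renewcommand{\arraystretch}{1.7}
\begin{tabular}{|c|c|c|c|}
\hline Format & Cactus barrier & New barrier & Sharpness\\
\hline $d=2k$ & $\binom{n+k}{n}+\binom{n+k-1}{n}$ & $\binom{n+k}{n}$ & exact\\
\hline $d=3$, $n$ even & $2n+2$ & $\frac{2(n+1)(n+2)}{n+4}$ & exact\\
\hline $d=2k+1$ & $2\binom{n+k}{n}$ & $\lambda(n,d)$ & see Proposition \ref{betti}\\
\hline $m\times m\times m$ & $6m-4$ & $2m+4$ & up to an additive $8$\\
\hline
\end{tabular}
\end{center}
\medskip

Our method loosely resembles that of \cite{KKRSSY}, where the apolarity pairing of a quartic is cut in the middle degree. Outside the complete intersection case, the quadrics of the apolar ideal generate a saturated ideal. This lower half determines the Betti table, and in most strata the doubling construction builds the general apolar ring from an apolar scheme and its dual. An arbitrary flattening has no grading to cut. It does have an image sheaf, and we cut that sheaf at the middle slope $d/2$. The cut is a saturated subsheaf, and the pairing is bounded by the sections of the lower half and of the dual of the upper half. For tensors we again bound the pairing by two such halves, now constructed one factor at a time. In odd degree, equality is read off from the Betti table of the apolar ring, the invariant that stratifies quartics in \cite{KKRSSY}.

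We leave two questions open.

\begin{question}
What is the exact value of $\beta(v_d(\PP^n))$ for odd $d$, outside case (2) of Theorem \ref{forms}?
\end{question}

\begin{question}
For tensors in $(\CC^m)^{\otimes d}$ with $d\ge4$ fixed, is the potency asymptotic to $m^{d/2}$ for even $d$, and to $2m^{(d-1)/2}$ for odd $d$?
\end{question}

\subsection{Organization of the paper}
\begin{enumerate}
\item Section \ref{prelim} introduces covers, reviews the earlier barriers, and collects the facts we need on matrices of bounded rank and on slopes.
\item Section \ref{half} proves the upper bound for forms.
\item Section \ref{sharp} finds forms that attain it, and completes the proofs of Theorem \ref{forms} and Corollary \ref{cactus}.
\item Section \ref{linear} bounds the size of a matrix of linear forms in terms of its rank and its covers.
\item Section \ref{trilinear} reduces trilinear matrices to linear ones and proves Theorem \ref{tensors}.
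\end{enumerate}

\subsection{Notation}
We work over $\CC$. The ring $S=\CC[x_0,\ldots,x_n]$ acts on $R=\CC[y_0,\ldots,y_n]$ by differentiation. A form $F\in R_d$ has annihilator $F^\perp$ and apolar ring $A_F=S/F^\perp$, with Betti numbers $b_{ij}(A_F)=\dim\Tor_i^S(A_F,\CC)_j$.

A matrix $\Phi$ is viewed both as a bilinear form $\Phi(w,v)$ on a product $W\times V$ of finite dimensional spaces and as a map $V\to W^*$. We write $\Phi v\in W^*$ and $w\Phi\in V^*$. For a family $M$ of matrices, $\rho(M)$ is the largest rank of a member.

\begin{example}\label{cat}
The middle catalecticant of $F\in R_{2k}$ is the form $(g,h)\mapsto gh\circ F$ on $S_k\times S_k$. It has rank one when $F=l^{2k}$. Choose linear forms $l_i$ whose $k$-th powers are a basis of $R_k$. In the dual basis, the catalecticant of $\sum l_i^{2k}$ is diagonal and invertible. Hence $\beta(v_{2k}(\PP^n))\ge\binom{n+k}{n}$.
\end{example}

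\section{Preliminaries}\label{prelim}

\subsection{Flattenings and covers}
A flattening is determined by its values on the cone over $X$. For $X=v_d(\PP^n)$ it is therefore a matrix with entries in $S_d$. For the Segre variety of $A\otimes B\otimes C$ it is a matrix $M(x,y,z)$ that is trilinear in $(x,y,z)\in A\times B\times C$.

\begin{definition}
A {\em cover} of a family $M$ of bilinear forms on $W\times V$ is a pair of subspaces $(W_0,V_0)$ such that every member vanishes on $W_0\times V_0$. Its {\em cost} is $\codim W_0+\codim V_0$. The least cost of a cover is $\kappa(M)$.
\end{definition}

A cover of a family is also a cover of its linear span. So for a flattening,
\begin{equation}\label{coverbound}
\rk M(F)\le\kappa(M)\quad\text{for all } F\in\cT .
\end{equation}
All our upper bounds are bounds for $\kappa(M)/\rho(M)$.

\subsection{Barriers: history and techniques}
The bound of \cite{EGOW} comes from factoring $M$ over a power series ring at a general point of $X$ and truncating. It was refined and extended in \cite{GMOW}, from which we take the word potency. Ga\l\k{a}zka \cite{Ga} showed that vector bundle equations for $\Sec_r(X)$ vanish on the $r$-th {\em cactus variety}, the closure of the union of the spans of subschemes of length at most $r$. Buczy\'nski \cite{Bu} gives a general account. Bounds for cactus rank, such as those of Bernardi--Ranestad \cite{BR}, thereby become barriers. In these arguments the truncation or the scheme is chosen without regard to $M$. Our gain comes from adapting the cover to $M$.

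Several of our tools are classical. Covers are the compression spaces of Eisenbud--Harris \cite{EH}, who also study a space of matrices through its image sheaf. The number $\kappa$ is the noncommutative rank of the span \cite{FR}. Proposition \ref{sections} is a version for $\PP^n$ of the Le Potier--Simpson estimate \cite[\S3.3]{HL}, with no error term depending on the rank. Its proof is the degree count behind the Pl\"ucker formulas. Sharp bounds of this kind on $\PP^2$ are due to Coskun--Huizenga--Raha \cite{CHR}.

Our theorems concern only the method of Definition \ref{flatdef}. They do not limit border substitution, which reaches $2.02m$ \cite{LM}, or matrices with nonlinear entries \cite{DoM}.

\subsection{Matrices of bounded rank}
The next lemma is a two parameter form of identities of Flanders \cite{Fl} and Atkinson \cite{At}.

\begin{lemma}\label{jets}
Let $\Phi=\Phi_0+s\Phi_1+t\Phi_2+st\Phi_{12}$ be a family of forms on $W\times V$ with $\rk\Phi\le\rk\Phi_0$ for all $s,t\in\CC$.
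\begin{enumerate}
\item $\Phi_i(\ker\Phi_0)\subset\im\Phi_0$ for $i=1,2$, and likewise for the transposes.
\item Suppose $\Phi_0v=0$, $w\Phi_0=0$, and $\Phi_iv=\Phi_0v_i$, $w\Phi_i=w_i\Phi_0$ for $i=1,2$. Then
\[
\Phi_0(w_1,v_1)=0,\qquad \Phi_{12}(w,v)=\Phi_0(w_1,v_2)+\Phi_0(w_2,v_1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a maximal invertible submatrix of $\Phi_0$. Let $G$ be the inverse of the corresponding submatrix of $\Phi$, extended by zeros. Then $G$ is regular at the origin, and the rank hypothesis gives $\Phi=\Phi G\Phi$. For $v\in\ker\Phi_0$, the linear terms of $\Phi v=\Phi G\Phi v$ give $\Phi_iv=\Phi_0G(0)\Phi_iv$. This is (1).

For (2) put $\tilde v=v-sv_1-tv_2$ and $\tilde w=w-sw_1-tw_2$. Both $\Phi\tilde v$ and $\tilde w\Phi$ vanish to order two at the origin, so $\Phi(\tilde w,\tilde v)=(\tilde w\Phi)G(\Phi\tilde v)$ vanishes to order four. Its quadratic part is
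\[
-s^2\Phi_1(w,v_1)-t^2\Phi_2(w,v_2)+st\bigl(\Phi_{12}(w,v)-\Phi_1(w,v_2)-\Phi_2(w,v_1)\bigr).
\]
Set this equal to zero and substitute $w\Phi_i=w_i\Phi_0$.
\end{proof}

\subsection{Slopes}
The slope of a nonzero torsion free sheaf on $\PP^n$ is its degree divided by its rank. We use the following facts from \cite{HL}.
\begin{enumerate}
\item A torsion free sheaf $\cG$ has a Harder--Narasimhan filtration, with torsion free semistable factors whose slopes decrease from $\mu_{\max}(\cG)$ to $\mu_{\min}(\cG)$. Every subsheaf has slope at most $\mu_{\max}(\cG)$, and $\mu_{\max}(\cG^\vee)=-\mu_{\min}(\cG)$ \cite[\S1.6]{HL}.
\item A tensor product of semistable sheaves is semistable modulo torsion \cite[Theorem 3.1.4]{HL}.
\item The cotangent bundle $\Omega$ of $\PP^n$ is stable, of slope $-(n+1)/n$ \cite[\S1.4]{HL}.
\end{enumerate}
Since $\Sym^j\Omega$ is a summand of $\Omega^{\otimes j}$, these facts give
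\begin{equation}\label{slope}
\mu_{\max}(\cG\otimes\Sym^j\Omega)\le\mu_{\max}(\cG)-\frac{j(n+1)}{n}.
\end{equation}

\section{The two halves of a flattening}\label{half}

We first bound the sections of a sheaf of bounded slope. We then apply the bound to each half of a matrix of forms.

\begin{proposition}\label{sections}
Let $\cG$ be a torsion free sheaf of rank $r$ on $\PP^n$ with $\mu_{\max}(\cG)\le\mu$. Let $k\ge0$ be an integer with $(k+1)(n+1)>n\mu$. Then
\[
h^0(\cG)\le r\binom{n+k}{n}\frac{n+k+1}{(k+1)(n+1)-n\mu}.
\]
In particular, if $\mu_{\max}(\cG)\le d/2$, then $h^0(\cG)\le r\,\lambda(n,d)$.
\end{proposition}

\begin{proof}
Put $H=H^0(\cG)$ and $h=\dim H$. Let $U\subset\PP^n$ be the open set where $\cG$ is locally free. Its complement has codimension at least two, so degrees may be computed on $U$. The bundles of principal parts on $U$ fit into exact sequences
\[
0\to\cG\otimes\Sym^j\Omega\to\cP^j(\cG)\to\cP^{j-1}(\cG)\to0,\qquad \cP^{-1}(\cG)=0.
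\]
Let $\cK_j$ be the kernel of the Taylor map $H\otimes\cO_U\to\cP^{j-1}(\cG)$. Then $\cK_0=H\otimes\cO_U$, and $\cK_j/\cK_{j+1}$ embeds in $\cG\otimes\Sym^j\Omega$. For large $j$ the Taylor map is injective at a given point of $U$, so $\cK_j=0$. The ranks $r_j=\rk(\cK_j/\cK_{j+1})$ therefore satisfy
\[
\sum_j r_j=h,\qquad r_j\le r\binom{n+j-1}{j}.
\]
The trivial bundle has degree zero, so \eqref{slope} gives
\[
0=\sum_j\deg(\cK_j/\cK_{j+1})\le\sum_jr_j\Bigl(\mu-\frac{j(n+1)}{n}\Bigr).
\]
That is, $\sum_j jr_j\le hn\mu/(n+1)$. Hence
\begin{align*}
h\Bigl(k+1-\frac{n\mu}{n+1}\Bigr)&\le\sum_j(k+1-j)\,r_j\\
&\le r\sum_{j=0}^k(k+1-j)\binom{n+j-1}{j}=r\binom{n+k+1}{n+1}.
\end{align*}
Since $(n+1)\binom{n+k+1}{n+1}=(n+k+1)\binom{n+k}{n}$, this is the first claim. For the second take $\mu=d/2$ and $k=\lfloor d/2\rfloor$. The denominator is then $n+k+1$ for even $d$, and $n/2+k+1$ for odd $d$.
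\end{proof}

\begin{proposition}\label{formcover}
Every matrix $M$ with entries in $S_d$ satisfies $\kappa(M)\le\lambda(n,d)\,\rho(M)$.
\end{proposition}

\begin{proof}
View $M$ as a map $V\otimes\cO\to W^*\otimes\cO(d)$ on $\PP^n$. Its image $\cE$ is torsion free of rank $\rho(M)$. Each $v\in V$ gives a section of $\cE$, each $w\in W$ gives a map $\cE\to\cO(d)$, and their composite is the form $M(w,v)$.

Let $\cE'\subset\cE$ be the term of the Harder--Narasimhan filtration made of the factors of slope greater than $d/2$. It may be $0$ or $\cE$. Set
\[
V_0=\ker\bigl(V\to H^0(\cE/\cE')\bigr),\qquad
W_0=\ker\bigl(W\to\Hom(\cE',\cO(d))\bigr).
\]
A vector in $V_0$ gives a section of $\cE'$, and a vector in $W_0$ kills $\cE'$. So $(W_0,V_0)$ is a cover, and
\[
\kappa(M)\le h^0(\cE/\cE')+h^0\bigl((\cE')^\vee(d)\bigr).
\]
Each of the two sheaves on the right is zero, or torsion free with $\mu_{\max}\le d/2$. Their ranks add up to $\rho(M)$. Now apply Proposition \ref{sections}.
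\end{proof}

\section{Betti tables and forms that attain the bound}\label{sharp}

Let $d=2k+1$ and $n=2p$. The {\em Koszul flattening} of $F\in R_d$, introduced in \cite{LO1}, is the composite
\[
K(F):\ \Lambda^{p+1}S_1\otimes S_k\xrightarrow{\ \partial\ }\Lambda^pS_1\otimes S_{k+1}\longrightarrow\Lambda^pS_1\otimes R_k,
\]
where $\partial$ is the Koszul differential and the second map differentiates $F$. Its distance from the bound of Theorem \ref{forms} is one entry of the Betti table.

\begin{proposition}\label{betti}
If $(F^\perp)_k=0$, then
\[
\frac{\rk K(F)}{\rho(K)}=\lambda(n,d)-\frac{b_{p+1,\,p+k+1}(A_F)}{\binom np}.
\]
\end{proposition}

\begin{proof}
The rank of $K(l^d)$ is the rank of contraction with $l$ from $\Lambda^{p+1}S_1$ to $\Lambda^pS_1$. So $\rho(K)=\binom np$.

The Koszul complex of $S$ is exact in positive degrees. Hence the image of $\partial$ is the space $Z$ of cycles in $\Lambda^pS_1\otimes S_{k+1}$, which is $H^0(\Omega^p(p+k+1))$. By Bott's formula,
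\[
\dim Z=\binom{n+k+1}{p+k+1}\binom{p+k}{p}
=\binom np\binom{n+k}{n}\frac{n+k+1}{p+k+1}=\binom np\lambda(n,d).
\]
The kernel of the second map on $Z$ is the space of cycles in $\Lambda^pS_1\otimes(F^\perp)_{k+1}$. Since $(F^\perp)_k=0$, the Koszul complex of $F^\perp$ has no boundaries there. The kernel is therefore
\[
\Tor^S_p(F^\perp,\CC)_{p+k+1}=\Tor^S_{p+1}(A_F,\CC)_{p+k+1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{forms}]
The upper bound follows from \eqref{coverbound} and Proposition \ref{formcover}. We treat the two cases of equality in turn.
\begin{description}
\item[Case $d$ even] This is Example \ref{cat}.
\item[Case $d=3$, $n=2p$] Take a general curve of genus $g=2p+3$. Voisin \cite{Vo} proved Green's conjecture for it, which says that its canonical ring has $b_{p+1,p+2}=0$. An Artinian reduction of this ring has the same Betti table, and is Gorenstein with Hilbert function $(1,g-2,g-2,1)$. By Macaulay's theorem it is $A_F$ for a cubic $F$ in $g-2=n+1$ variables with $(F^\perp)_1=0$. Proposition \ref{betti} gives equality.\qedhere
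\end{description}
\end{proof}

\begin{proof}[Proof of Corollary \ref{cactus}]
The inequality $(n+1)\binom{n+k}{n}<\binom{n+2k}{n}$ reduces to $k>4$ for $n=2$, and to $2k^2-2k-9>0$ for $n=3$. So the range is nonempty. In this range the secant variety is proper, because its dimension is at most $r(n+1)-1$. For $n\le3$ finite Gorenstein subschemes of $\PP^n$ are smoothable, and so secant and cactus varieties coincide \cite{BB}. Finally, $r\ge\beta(v_{2k}(\PP^n))$ by Theorem \ref{forms}.
\end{proof}

\begin{remark}
Theorem \ref{forms} limits the largest bound over all forms. On a special form another flattening may still beat the catalecticant. The quartics of type $[400]$ in \cite{KKRSSY} have catalecticant rank $6$ and border rank $8$. For $y_0y_1y_2y_3$ a Young flattening detects this \cite{Oe}.
\end{remark}

\section{Matrices of linear forms}\label{linear}

In this section $N(x)$ is a form on $W\times V$ that depends linearly on $x\in A$, and $a=\dim A$. We call $N$ {\em concise in $V$} if no nonzero $v$ has $N(x)v=0$ for all $x$, and similarly for $W$. The following inequality says that a concise matrix of given rank cannot be both large and expensive to cover.

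\begin{proposition}\label{tradeoff}
If $N$ is concise in $V$ and in $W$, then
\[
\dim V+\dim W+(a-2)\kappa(N)\le 2a\,\rho(N).
\]
\end{proposition}

\subsection{Preparatory lemmas}
The first lemma will be used again in Section \ref{trilinear}.

\begin{lemma}\label{flag}
Let $Y,U,U',P,D$ be finite dimensional spaces, with $\dim Y=q\ge1$. Suppose we are given bilinear maps
\[
Y\times U\to P,\ (y,u)\mapsto u_y,\qquad Y\times U'\to\Hom(P,D),\ (y,w)\mapsto w_y,
\]
with $w_y(u_y)=0$ for all $y,u,w$. Let $r$ be the codimension in $U$ of the space $\{u\mid u_y=0\text{ for all }y\}$. Then there are subspaces $J_1,\ldots,J_q\subset P$ and $U'_1,\ldots,U'_q\subset U'$ such that
\begin{enumerate}
\item $w_y(J_i)=0$ for all $y\in Y$ and $w\in U_i'$,
\item $\sum_i\dim J_i=r$,
\item $\sum_i\dim(U'/U'_i)\le\dim P\cdot\dim D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $U_0=U$ and $J_0=P$. For $i=1,\ldots,q$ choose $y_i$ outside the span of $y_1,\ldots,y_{i-1}$ so that the map $U_{i-1}\to P$, $u\mapsto u_{y_i}$, has the largest rank among all $y\in Y$. A general vector satisfies both conditions. Let $U_i$ be the kernel of this map and $J_i$ its image. By Lemma \ref{jets}(1),
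\begin{equation}\label{nested}
u_y\in J_i\quad\text{for all } u\in U_i,\ y\in Y .
\end{equation}
This holds trivially for $i=0$ as well. In particular $J_i\subset J_{i-1}$. The $y_i$ are a basis of $Y$, so $U_q$ has codimension $r$ in $U$, which gives (2).

Let $U'_i=\{w\in U'\mid w_{y_i}(J_{i-1})=0\}$. By hypothesis $w_{y_i}(J_i)=0$ for every $w\in U'$. So $U'_i$ has codimension at most $\dim(J_{i-1}/J_i)\cdot\dim D$, and summing gives (3).

For (1), let $w\in U_i'$ and write an element of $J_i$ as $u_{y_i}$ with $u\in U_{i-1}$. Polarizing the hypothesis gives $w_y(u_{y_i})=-w_{y_i}(u_y)$. This is zero, since $u_y\in J_{i-1}$ by \eqref{nested}.
\end{proof}

\begin{lemma}\label{oneside}
If $N$ is concise in $V$, then $\dim V+(a-1)\kappa(N)\le2a\,\rho(N)$.
\end{lemma}

\begin{proof}
Write $\rho=\rho(N)$. If $a=1$, then $\dim V=\rho$, so assume $a\ge2$. Choose $x_0\ne0$ with $\rk N(x_0)=\rho$. Let $U\subset V$ and $U'\subset W$ be the two kernels of $N(x_0)$, each of codimension $\rho$, and put $P=V/U$.

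By Lemma \ref{jets}(1), for $u\in U$ there is a unique $u_x\in P$ with $N(x)u=N(x_0)u_x$. For $w\in U'$ the functional $w_x=wN(x)$ then vanishes on $U$, so it lies in $P^*$. Lemma \ref{jets}(2), applied to $N(x_0)+sN(x)$, gives $w_x(u_x)=0$. Both $u_x$ and $w_x$ vanish for $x=x_0$.

We may therefore apply Lemma \ref{flag} with $Y=A/\langle x_0\rangle$ and $D=\CC$. By conciseness, $r=\dim U=\dim V-\rho$. For each $i$, the space $U_i'$ and the preimage of $J_i$ in $V$ form a cover of $N$. Hence
\[
\kappa(N)\le\bigl(\rho+\dim(U'/U_i')\bigr)+\bigl(\rho-\dim J_i\bigr).
\]
Summing over $i=1,\ldots,a-1$ gives
\[
(a-1)\kappa(N)\le2(a-1)\rho+\rho-(\dim V-\rho)=2a\rho-\dim V.\qedhere
\]
\end{proof}

\subsection{Splitting along a cheapest cover}

\begin{proof}[Proof of Proposition \ref{tradeoff}]
Let $(W^\flat,V^\flat)$ be a cover of least cost. Put $P=V/V^\flat$ and $P'=W/W^\flat$, so that $\kappa(N)=\dim P+\dim P'$. The matrix $N$ induces linear matrices $N_1$ on $P'\times V^\flat$ and $N_2$ on $W^\flat\times P$. They are the diagonal blocks of a block triangular form of $N$, so
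\[
\rho(N_1)+\rho(N_2)\le\rho(N).
\]
A cover of $N_1$ of cost $s$ gives a cover of $N$ of cost $s+\dim P$. Hence $\kappa(N_1)\ge\dim P'$, and likewise $\kappa(N_2)\ge\dim P$. Moreover $N_1$ is concise in $V^\flat$, and $N_2$ is concise in $W^\flat$. Lemma \ref{oneside}, applied to $N_1$ and to the transpose of $N_2$, gives
\begin{align*}
\dim V-\dim P+(a-1)\dim P'&\le2a\,\rho(N_1),\\
\dim W-\dim P'+(a-1)\dim P&\le2a\,\rho(N_2).
\end{align*}
Add these two inequalities.
\end{proof}

\section{Matrices of trilinear forms}\label{trilinear}

Let $M(x,y,z)$ be a form on $W\times V$ that is trilinear in $(x,y,z)\in A\times B\times C$. Denote the dimensions of $A,B,C$ by $a,b,c$, and put $\rho=\rho(M)$. We extend a cheapest cover of a general linear slice of $M$ to a cover of $M$.

\begin{proposition}\label{reduction}
Assume $2\le b\le c$. There is a matrix $N$ of linear forms on $A$ with $\rho(N)=\rho$ and
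\[
\kappa(M)\le2a\rho+\Bigl(c-a+1+\frac{a}{b-1}\Bigr)\kappa(N).
\]
\end{proposition}

\begin{proof}
We construct the slice, derive a formula for $M$ on its kernels, and use the formula to build a cover.

\begin{description}
\item[The slice]
For $(y,z)\in B\times C$, the slice $M(-,y,z)$ defines maps $V\to A^*\otimes W^*$ and $W\to A^*\otimes V^*$. Choose $(y_0,z_0)$ general, so that both maps have their largest rank and $M(x,y_0,z_0)$ has rank $\rho$ for general $x$. Let $V_1$ and $W_1$ be the kernels of the two maps at $(y_0,z_0)$, and put $\bar V=V/V_1$ and $\bar W=W/W_1$. Then $M(x,y_0,z_0)$ induces a linear matrix $N(x)$ on $\bar W\times\bar V$. It is concise on both sides, and $\rho(N)=\rho$. Write $\nu=\kappa(N)$. By Proposition \ref{tradeoff},
\begin{equation}\label{slicecost}
\dim\bar V+\dim\bar W\le2a\rho-(a-2)\nu .
\end{equation}

\item[The formula]
Apply Lemma \ref{jets}(1) to the family of maps $V\to A^*\otimes W^*$. For $v\in V_1$, $y\in B$ and $z\in C$ it gives unique vectors $v_y,v^z\in\bar V$ such that, for all $x$,
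\[
M(x,y,z_0)v=M(x,y_0,z_0)v_y,\qquad M(x,y_0,z)v=M(x,y_0,z_0)v^z .
\]
They are linear in $v$, and linear in $y\in B/\langle y_0\rangle$ and $z\in C/\langle z_0\rangle$ respectively. Define $w_y,w^z\in\bar W$ for $w\in W_1$ in the same way.

For general $x$, Lemma \ref{jets}(2) applies to $M(x,y_0+sy,z_0+tz)$. It shows that for $v\in V_1$ and $w\in W_1$,
\begin{align}
N(x)(w_y,v_y)&=0,\label{skew}\\
M(x,y,z)(w,v)&=N(x)(w_y,v^z)+N(x)(w^z,v_y).\label{formula}
\end{align}
Both identities are linear in $x$, so they hold for all $x$.

\item[The cover]
Let $(W^\flat,V^\flat)$ be a cover of $N$ of cost $\nu$. Put $P=\bar V/V^\flat$ and $P'=\bar W/W^\flat$, and set
\[
V_2=\{v\in V_1\mid v_y\in V^\flat\text{ for all }y\},\quad
W_2=\{w\in W_1\mid w_y\in W^\flat\text{ for all }y\}.
\]
For $w\in W_2$, the rule $\bar v\mapsto N(-)(w_y,\bar v)$ kills $V^\flat$, so it defines a map $P\to A^*$. By \eqref{skew} we may apply Lemma \ref{flag} with
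\[
Y=B/\langle y_0\rangle,\qquad U=V_1,\qquad U'=W_2,\qquad D=A^* .
\]
Here $q=b-1$ and $r=\dim(V_1/V_2)$. The average over $i$ of
\[
(c-1)\dim(P/J_i)+\dim(W_2/U_i')
\]
is at most
\[
(c-1)\dim P-\frac{c-1}{b-1}\,r+\frac{a}{b-1}\dim P .
\]
Put $\gamma=c-1+a/(b-1)$. Since $c\ge b$, this average is at most $\gamma\dim P-r$. Choose an index that does not exceed the average. We obtain subspaces $J\subset P$ and $W_3\subset W_2$ with
\begin{gather}
N(x)(w_y,J)=0\quad\text{for all }x,y\text{ and all }w\in W_3,\label{kill1}\\
\dim(V_1/V_2)+(c-1)\dim(P/J)+\dim(W_2/W_3)\le\gamma\dim P.\label{cost1}
\end{gather}
Exchanging the roles of $V$ and $W$, we obtain $J'\subset P'$ and $V_3\subset V_2$ with
\begin{gather}
N(x)(J',v_y)=0\quad\text{for all }x,y\text{ and all }v\in V_3,\label{kill2}\\
\dim(W_1/W_2)+(c-1)\dim(P'/J')+\dim(V_2/V_3)\le\gamma\dim P'.\label{cost2}
\end{gather}
Finally, set
\begin{align*}
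V_4&=\{v\in V_3\mid v^z\bmod V^\flat\in J\text{ for all }z\},\\
W_4&=\{w\in W_3\mid w^z\bmod W^\flat\in J'\text{ for all }z\}.
\end{align*}
For $w\in W_4$ and $v\in V_4$, the first term of \eqref{formula} vanishes by \eqref{kill1}, and the second by \eqref{kill2}. So $(W_4,V_4)$ is a cover of $M$.

\item[The cost]
Since $z$ ranges over a space of dimension $c-1$,
\[
\dim(V_3/V_4)\le(c-1)\dim(P/J),\qquad\dim(W_3/W_4)\le(c-1)\dim(P'/J').
\]
Adding \eqref{cost1} and \eqref{cost2} now gives $\dim(V_1/V_4)+\dim(W_1/W_4)\le\gamma\nu$. With \eqref{slicecost} we conclude that
\[
\kappa(M)\le\dim\bar V+\dim\bar W+\gamma\nu\le2a\rho+(\gamma-a+2)\nu.\qedhere
\]
\end{description}
\end{proof}

\begin{proof}[Proof of Theorem \ref{tensors}]
By \eqref{coverbound} it is enough to bound $\kappa(M)/\rho$. Order the factors so that $(a,b,c)=(m_3,m_1,m_2)$, and take $N$ from Proposition \ref{reduction}. Proposition \ref{formcover}, with $d=1$ and $n=a-1$, gives
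\[
\rho\le\kappa(N)\le\frac{2a}{a+1}\,\rho<2\rho .
\]
If $a=b=c=m\ge2$, then
\[
\frac{\kappa(M)}{\rho}\le2m+\frac{2m-1}{m-1}\cdot\frac{2m}{m+1}=2m+\frac{4m^2-2m}{m^2-1}\le2m+4 .
\]
In general, put $\theta=m_2-m_3+1+m_3/(m_1-1)$. If $\theta\ge0$, use $\kappa(N)\le2\rho$ to get
\[
\frac{\kappa(M)}{\rho}\le2m_3+2\theta=2m_2+2+\frac{2m_3}{m_1-1}.
\]
If $\theta<0$, use $\kappa(N)\ge\rho$ to get
\[
\frac{\kappa(M)}{\rho}\le2m_3+\theta=m_2+m_3+1+\frac{m_3}{m_1-1}.
\]
Each of these is at most the stated bound.
\end{proof}

\begin{thebibliography}{KKRSSY}

\bibitem[At]{At} M.~D. Atkinson, {\em Primitive spaces of matrices of bounded rank II}, J. Austral. Math. Soc. Ser. A 34 (1983).

\bibitem[BB]{BB} W.~Buczy\'nska and J.~Buczy\'nski, {\em Secant varieties to high degree Veronese reembeddings, catalecticant matrices and smoothable Gorenstein schemes}, J. Algebraic Geom. 23 (2014).

\bibitem[BR]{BR} A.~Bernardi and K.~Ranestad, {\em On the cactus rank of cubic forms}, J. Symbolic Comput. 50 (2013).

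\bibitem[Bu]{Bu} J.~Buczy\'nski, {\em Cactus barriers}, arXiv:2602.11309.

\bibitem[CHR]{CHR} I.~Coskun, J.~Huizenga and N.~Raha, {\em Brill--Noether theory on the projective plane for bundles with many sections}, preprint.

\bibitem[DM]{DM} H.~Derksen and V.~Makam, {\em On non-commutative rank and tensor rank}, Linear Multilinear Algebra 66 (2018).

\bibitem[DoM]{DoM} M.~Dole\v{z}\'alek and M.~Micha\l{}ek, {\em Nonlinear methods for tensors: determinantal equations for secant varieties beyond cactus}, arXiv:2602.12762.

\bibitem[EGOW]{EGOW} K.~Efremenko, A.~Garg, R.~Oliveira and A.~Wigderson, {\em Barriers for rank methods in arithmetic complexity}, ITCS 2018.

\bibitem[EH]{EH} D.~Eisenbud and J.~Harris, {\em Vector spaces of matrices of low rank}, Adv. Math. 70 (1988).

\bibitem[Fl]{Fl} H.~Flanders, {\em On spaces of linear transformations with bounded rank}, J. London Math. Soc. 37 (1962).

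\bibitem[FR]{FR} M.~Fortin and C.~Reutenauer, {\em Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank}, S\'em. Lothar. Combin. 52 (2004).

\bibitem[Ga]{Ga} M.~Ga\l\k{a}zka, {\em Vector bundles give equations of cactus varieties}, Linear Algebra Appl. 521 (2017).

\bibitem[GMOW]{GMOW} A.~Garg, V.~Makam, R.~Oliveira and A.~Wigderson, {\em More barriers for rank methods, via a ``numeric to symbolic'' transfer}, FOCS 2019.

\bibitem[HL]{HL} D.~Huybrechts and M.~Lehn, {\em The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem[KKRSSY]{KKRSSY} G.~Kapustka, M.~Kapustka, K.~Ranestad, H.~Schenck, M.~Stillman and B.~Yuan, {\em Quaternary quartic forms and Gorenstein rings}, arXiv:2111.05817.

\bibitem[KMW]{KMW} P.~K. Kothari, A.~Moitra and A.~S. Wein, {\em Overcomplete tensor decomposition via Koszul--Young flattenings}, arXiv:2411.14344.

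\bibitem[La]{La} J.~M. Landsberg, {\em Nontriviality of equations and explicit tensors in $\CC^m\otimes\CC^m\otimes\CC^m$ of border rank at least $2m-2$}, J. Pure Appl. Algebra 219 (2015).

\bibitem[LM]{LM} J.~M. Landsberg and M.~Micha\l{}ek, {\em Towards finding hay in a haystack: explicit tensors of border rank greater than $2.02m$ in $\CC^m\otimes\CC^m\otimes\CC^m$}, Theory Comput. 21 (2025).

\bibitem[LO1]{LO1} J.~M. Landsberg and G.~Ottaviani, {\em Equations for secant varieties of Veronese and other varieties}, Ann. Mat. Pura Appl. 192 (2013).

\bibitem[LO2]{LO2} J.~M. Landsberg and G.~Ottaviani, {\em New lower bounds for the border rank of matrix multiplication}, Theory Comput. 11 (2015).

\bibitem[Oe]{Oe} L.~Oeding, {\em Border ranks of monomials}, arXiv:1608.02530.

\bibitem[Vo]{Vo} C.~Voisin, {\em Green's canonical syzygy conjecture for generic curves of odd genus}, Compos. Math. 141 (2005).

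\end{thebibliography}

\end{document}
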